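\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\BE}{\mathbb E}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\tG}{\widetilde G}
\newcommand{\hR}{\widehat R}
\newcommand{\can}{\mathrm{can}}

\title{The logarithm and $\BE_n$ complex orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a complex orientation of a commutative ring spectrum, we ask for which
$n$ it refines to a map of $\BE_n$-rings out of $MU$. Rezk's logarithm
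attaches a $p$-adic measure to the orientation. We show that the orientation
is $\BE_{2j+1}$ exactly when this measure is divisible by $p^{jb}$ on
$p^b\BZ_p^\times$ for every $b$. This holds for all $p$-complete even
Landweber exact rings of height at most 2, and for Morava $E$-theories of
height at most $p$ over algebraically closed fields. By computing with a Hecke
operator, we show that the same congruences characterize
$\BE_{2j+2}$-orientations at height 1, and at height 2 over algebraically
closed residue fields. As an example, we find how commutative Hirzebruch's
$\chi_y$-genus is.
\end{abstract}

\maketitle

\section{Introduction}

A complex orientation of a commutative ring spectrum $R$ amounts to a map
$MU\to R$ of homotopy ring spectra. We say that the orientation \emph{is}
$\BE_n$ if this map refines to one of $\BE_n$-rings. The problem of
recognizing such orientations for finite $n$ was taken up by Chadwick and
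Mandell \cite{CM}. They show that every orientation of an even ring is
$\BE_2$, and that some are not $\BE_4$.

The case $n=\infty$ has received the most attention. Ando found a necessary
condition in terms of isogenies \cite{Ando,AHS04}. Its sufficiency is known
$K(1)$-locally by work of Walker and of Hopkins and Lawson \cite{Walker,HL},
and for even Landweber exact rings of height at most 2 by a theorem of Senger
\cite{Senger}. At arbitrary height, Burklund, Schlank, and Yuan show that
$\BE_\infty$-orientations exist for Morava $E$-theories over algebraically
closed fields \cite{BSY}.

For $3\le n<\infty$, there are examples and there are obstructions. An
$\BE_4$-orientation of Morava $E$-theory is constructed in
\cite[Corollary 5.12]{BHLS}. Building on Johnson and Noel \cite{JN}, Carmeli
and Luecke obtain obstructions from power operations, which rule out certain
$p$-typical $\BE_n$-orientations \cite{CL} (see also \cite{atyp}). We know of
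no necessary and sufficient condition in the literature for these $n$, even
when $R$ is $K$-theory.

In this paper, we give such a condition. The $K(1)$-local logarithm turns an
orientation $x$ into a measure $\mu_x$ on $\BZ_p$ (Definition \ref{def:C}).
For $j\ge0$, consider the congruences
\begin{equation*}
 \mu_x|_{p^b\BZ_p^\times}\equiv0\pmod{p^{jb}}\qquad\text{for all }b\ge1.
 \tag{$C_j$}
\end{equation*}
If $R$ is $p$-complete, even, and Landweber exact of height at most 2, then $x$
is $\BE_{2j+1}$ if and only if it satisfies $(C_j)$. This is Theorem
\ref{thm:two}, and it covers $K$-theory and $TMF_1(N)$, $N\ge4$, completed at
any prime not dividing the level. The theorem also shows that $x$ is then
$\BE_{2j+2}$, provided that the height-2 points of $R$ are Lubin--Tate with
algebraically closed residue fields. For these rings, the problem is thus
settled for every finite $n$. Theorem \ref{thm:high} extends the criterion for
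odd $n$ to Morava $E$-theories of any height $h\le p$ over algebraically closed
fields.

The congruence with $b=1$ is a truncated form of Ando's equation (Remark
\ref{rmk:ando}). In contrast to the case $n=\infty$, it is not sufficient.
Example \ref{ex:chi} exhibits orientations of $K$-theory that satisfy Ando's
equation modulo any prescribed power of $p$ and yet are not $\BE_3$.

Like Ando, Hopkins, and Rezk \cite{AHR} and Senger \cite{Senger}, we study the
units of $R$ by chromatic fracture and Rezk's logarithms \cite{log}. Section
\ref{sec:obs} reduces the resulting additive problems to primitive classes on
$BSU$, and Section \ref{sec:one} solves them at height 1. The main step is
Section \ref{sec:descent}, where we show that a solution over the ordinary
locus extends across the points of higher height. The solutions are glued in
Sections \ref{sec:two} and \ref{sec:high}. We do not settle the case of even
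$n$ beyond the rings described above, nor that of heights greater than $p$.

\subsection{Conventions}

We fix a prime $p$. Spaces are identified with their suspension spectra, and
cohomology is reduced unless we refer to its ring structure.

We call an $\BE_\infty$-ring $S$ \emph{admissible} if it is $p$-complete, even,
and Landweber exact. In particular, $p,v_1,v_2,\ldots$ is a regular sequence
on $S_*$. It has \emph{height at most} $h$ if $S_*/(p,v_1,\ldots,v_h)=0$. For
$t\ge1$, the localization $L_{K(t)}S$ is again admissible, with homotopy
$(v_t^{-1}S_*)^\wedge_{(p,\ldots,v_{t-1})}$ (see \cite{Hovey}). Throughout,
$R$ is admissible.

\begin{center}
\begin{tabular}{ll}
 $K$, $\beta$ & $p$-complete $K$-theory and its Bott class\\
 $L$, $u$ & the tautological line bundle on $\CP$ and its first Chern class\\
 $Y_m$ & $\Omega^\infty\Sigma^mku$, so that $Y_2=BU$, $Y_4=BSU$, $Y_6=BU\langle6\rangle$\\
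 $G$ & the connected cover of the spectrum $gl_1R$ of units\\
 $R_1$ & $L_{K(1)}R$\\
 $\ell_t$ & Rezk's logarithm $L_{K(t)}G\xrightarrow{\sim}L_{K(t)}R$, natural in $R$
\end{tabular}
\end{center}

\section{From orientations to primitive classes on $BSU$}
\label{sec:obs}

In this section, we express the $\BE_n$ property as the vanishing of a class in
$G$-cohomology. We then compute the groups in which its logarithms live.

\subsection{Obstruction classes}

Let $X_n=\Sigma^{-n}\Sigma^\infty Y_{n+2}$. There is a sequence of spectra
\[
 \CP\to X_0\to X_1\to\cdots\to\Sigma^2ku\to\Sigma G,
\]
where the first map classifies $L-1$ and the last comes from the
$J$-homomorphism. Write $Z_n$ for the cofiber of $\CP\to X_n$.

By the universal property of Thom spectra \cite[Theorem 3.5 and Lemma
3.15]{AB}, an $\BE_n$-map $MU\to R$ is a nullhomotopy of $X_n\to\Sigma G$.
Its restriction to $\CP$ is the underlying orientation. Thus an orientation
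$x$ determines a class
\[
 o_n(x)\in G^1(Z_n)
\]
that vanishes if and only if $x$ is $\BE_n$. It is natural in $R$, and
$o_{n+1}(x)$ restricts to $o_n(x)$. Any other orientation has the form $xf$
with $f\in G^0(\CP)=1+R^0(\CP)$, and
\begin{equation}\label{torsor}
 o_n(xf)=o_n(x)+\partial f,
\end{equation}
where $\partial$ is the connecting map.

Suppose that $R$ has height at most $h$, and let
$\tG=L_{K(1)\vee\cdots\vee K(h)}G$. By \cite[Theorem 4.11]{AHR}, the fiber of
$G\to L_hG$ has no homotopy above degree $h$. Since $G$ is $p$-complete and
$\tG$ is the $p$-completion of $L_hG$, the fiber of $G\to\tG$ has no homotopy
above degree $h+1$. Hence
\begin{equation}\label{disc}
 G^1(Z)\to\tG^1(Z)\text{ is injective for every $(h+2)$-connected spectrum }Z.
\end{equation}

\begin{lem}\label{lem:conn}
For $n\ge2$, the spectrum $Z_n$ is $4$-connected.
\end{lem}

\begin{proof}
By Freudenthal's theorem, $\pi_iX_n\cong\pi_i\Sigma^2ku$ for $i\le4$. The map
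$\pi_i^s\CP\to\pi_i\Sigma^2ku$ is bijective for $i\le3$. It is onto for $i=4$,
because a stable map $S^4\to\mathbb{CP}^2$ of degree 2 pulls $L-1$ back to a
generator.
\end{proof}

\subsection{Quasi-logarithms}

The condition $(C_0)$ is empty, and every orientation of $R$ is $\BE_2$
\cite[Theorem 1.2]{CM}. In all proofs, we therefore fix $j\ge1$.

Multiplication by $\beta^{j-1}$ gives the vertical maps in the diagram
\[
\xymatrix@R=16pt{
 \CP\ar[r]&X_{2j}\ar[r]\ar[d]&X_{2j+1}\ar[r]\ar[d]&X_{2j+2}\ar[d]\\
 &W_0\ar[r]&W_1\ar[r]&W_2,}
\]
where $W_i=\Sigma^{-2j-i}\Sigma^\infty Y_{4+i}$. The map $Y_{m+2}\to Y_m$ has
fiber $K(\BZ,m-1)$, which is $K(t)$-acyclic for $m\ge t+3$ \cite{RW}. Thus
\begin{equation}\label{equiv}
\begin{split}
 &X_{2j}\to W_0\text{ is a $K(1)$-equivalence,}\\
 &X_{2j+2}\to W_2\text{ is a $K(1)$- and a $K(2)$-equivalence.}
\end{split}
\end{equation}

Given an admissible ring $S$, let $P(S)\subset S^0(W_0)=S^{2j}(Y_4)$ be the
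group of primitive classes, and let
\[
 \rho\colon P(S)\to S^0(\CP)
\]
be the restriction. Both are natural for all maps of \emph{spectra}.

The Chern--Dold character embeds the ring $S^*(\CP)$ in
$(S_*\otimes\BQ)[[u]]$, and similarly for $\CP\times\CP$. We call the series
in the image \emph{integral}. The invariant derivation $D=d/du$ preserves
integrality. Write
\[
 \delta\eta=\eta(u_1+u_2)-\eta(u_1)-\eta(u_2).
\]
Following Katz \cite{Katz}, we call $\eta\in u^2(S_*\otimes\BQ)[[u]]$ a
\emph{quasi-logarithm} if $\delta\eta$ is integral. We will use the following
identity twice. If $Q$ is a polynomial in $u$ of degree $d\ge2$ with leading
coefficient $c$, and $D_1=\partial/\partial u_1$, then
\begin{equation}\label{top}
 D_1^{d-2}\delta Q-\big(D_1^{d-2}\delta Q\big)\big|_{u_1=0}=d!\,c\,u_1u_2.
\end{equation}

\begin{lem}\label{lem:ql}
The group $P(S)$ is that of quasi-logarithms of cohomological degree $2j$, and
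\[
 \rho(\eta)=D^j\eta-(D^j\eta)(0).
\]
Moreover, $\rho$ is injective.
\end{lem}

\begin{proof}
The algebra $S_*Y_4$ is polynomial on even classes. It is generated by the
image of the map $\CP\times\CP\to Y_4$ that classifies $(L_1-1)(L_2-1)$
\cite[Section 2]{AHS01}. A rational primitive class has the form
$\sum_{d\ge2}c_d\,d!\,\mathrm{ch}_d$. It pulls back to $\delta\eta$, where
$\eta=\sum c_du^d$. As it is a derivation on homology, it is integral if and
only if $\delta\eta$ is.

The map $\Sigma^{2j}\CP\to Y_4$ classifies the product of $L-1$ with a
generator of $\widetilde K(S^{2j})$. It pulls $d!\,\mathrm{ch}_d$ back to
$d!\,u^{d-j}/(d-j)!$ if $d>j$, and to zero otherwise. This gives the formula
for $\rho$.

Suppose that $\eta\ne0$ and $\rho(\eta)=0$. Then $\eta$ is a polynomial.
Applying $\partial/\partial u_2$ to \eqref{top}, we find a nonzero integral
series $g$ that is a constant multiple of $u$. It satisfies $[p]^*g=pg$. Now
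$[p]^*$ is injective modulo $p$, since $v_1$ is not a zero divisor there. Thus
$g/p$ is integral. By induction, $g$ is divisible by all powers of $p$, a
contradiction.
\end{proof}

The next lemma follows the delooping argument of \cite{CM}.

\begin{lem}\label{lem:deloop}
Let $S$ be admissible.
\begin{enumerate}[(i)]
 \item The groups $S^*(W_2)$ are even, and $S^0(W_2)\to S^0(W_0)$ has image
 $P(S)$.
 \item Restriction maps the primitives in $S^0(W_1)$ bijectively onto $P(S)$.
 \item The cofiber $C$ of $W_0\to W_2$ has free integral homology of finite
 type.
\end{enumerate}
\end{lem}

\begin{proof}
Write $S_*Y_4=S_*[y_i]$. The bar spectral sequence for $Y_5$ is generated by
its 1-line, so it collapses. As $S_*$ is torsion-free, $S_*Y_5$ is exterior on
the suspensions $\sigma y_i$. The bar spectral sequence for $Y_6$ is then a
divided power algebra on the even classes $\sigma^2y_i$, and it collapses too.

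Hence suspension identifies the indecomposables of $S_*Y_4$ with those of
$S_*Y_5$. It maps these isomorphically onto a summand of $S_*Y_6$ with free
complement. Dualizing gives (i) and (ii). The same argument in integral
homology gives (iii).
\end{proof}

\begin{prop}\label{prop:add}
Let $S$ be admissible.
\begin{enumerate}[(i)]
 \item Every class in $\rho P(S)$ extends over $X_{2j+2}$.
 \item If $S$ is $K(1)$-local, every class in $S^0(\CP)$ that extends over
 $X_{2j+1}$ lies in $\rho P(S)$.
 \item If $S$ is $K(1)$-local or $K(2)$-local, then
 \[
  S^1(Z_{2j+2})\cong S^0(\CP)/\rho P(S).
 \]
 Moreover, $S^0(C)\to S^0(Z_{2j+2})$ is onto, and
 $S^0(Z_{2j+2})\to S^0(Z_{2j+1})$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{lem:deloop}\,(i). For (ii), a class on
$X_{2j+1}$ restricts to a primitive class in $S^{2j}(Y_{2j+2})$. By
\eqref{equiv}, this comes from $P(S)$.

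For (iii), we have $S^*(X_{2j+2})\cong S^*(W_2)$ by \eqref{equiv}, so the
isomorphism follows from Lemma \ref{lem:deloop}\,(i). Since $S^{-1}(\CP)=0$,
each $S^0(Z_n)$ is the kernel of $S^0(X_n)\to S^0(\CP)$. Let $H\in S^0(W_2)$
vanish on $\CP$. As $\rho$ is injective, $H$ vanishes on $W_0$, and so it
comes from $C$. Its restriction to $W_1$ is primitive, hence zero by Lemma
\ref{lem:deloop}\,(ii). Thus $H$ vanishes on $X_{2j+1}$.
\end{proof}

\section{Congruences at height 1}
\label{sec:one}

The purpose of this section is to make the $K(1)$-local obstruction explicit.

Let $R'=L_{K(1)}(K\wedge R)$. If $R$ is already a $K(1)$-local commutative
$K$-algebra, we may take $R'=R$ instead. Write $V=\pi_0R'$. The ring
$(R')^0(\CP)=V[[L-1]]$ is that of $V$-valued measures on $\BZ_p$, where $L^z$
is the Dirac measure at $z$. The operator $D$ multiplies a measure by $z$, up
to a power of $\beta$ that we suppress. The $K(1)$-local power operation
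$\psi$ is a ring endomorphism of $V[[L-1]]$. It preserves $V$ and sends $L$ to
$L^p$.

The Todd orientation $\beta^{-1}(L-1)$ of $K$ is $\BE_\infty$ \cite{Joachim}.

\begin{defn}\label{def:C}
Given an orientation $x$ of $R$, write its image in $R'$ as
$\beta^{-1}(L-1)f$, with $f\in1+(L-1)V[[L-1]]$. Define $\mu_x$ to be the
measure
\[
 \ell_1(f)=\frac1p\log\frac{f^p}{\psi f}
\]
(see \cite[Theorem 1.9]{log}). We say that $x$ \emph{satisfies} $(C_j)$ if the
restriction of $\mu_x$ to $p^b\BZ_p^\times$ is divisible by $p^{jb}$ for all
$b\ge1$.
\end{defn}

\begin{lem}\label{lem:meas}
An orientation $x$ satisfies $(C_j)$ if and only if $\mu_x\in\rho P(R')$.
\end{lem}

\begin{proof}
Let $\eta$ be a quasi-logarithm over $R'$. Then $\delta\eta$ is a 2-cocycle on
the multiplicative formal group, with values in the additive group. The
Hochschild cohomology of the diagonalizable group $\mu_{p^a}$ vanishes in
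positive degrees. So $\delta\eta$ is the coboundary of a unique function on
each $\mu_{p^a}$, and hence of an element in
$V[[L-1]]=\lim_aV[L]/(L^{p^a}-1)$. Thus $\eta$ is integral up to a multiple of
$u$. Conversely, an integral series gives a quasi-logarithm once we remove its
terms of degree at most 1. It follows that $\rho P(R')$ is the image of $D^j$
on $V[[L-1]]/V$.

Restriction identifies $V[[L-1]]/V$ with the product, over $b\ge0$, of the
modules of measures on $p^b\BZ_p^\times$. On the $b$'th factor, $D^j$ is
multiplication by $p^{jb}$ times a unit function.
\end{proof}

\begin{prop}\label{prop:one}
Let $x$ be an orientation of $R$.
\begin{enumerate}[(i)]
 \item If $x$ is $\BE_{2j+1}$, it satisfies $(C_j)$.
 \item If $x$ satisfies $(C_j)$, then $\ell_1o_{2j+2}(x)=0$ in
 $R_1^1(Z_{2j+2})$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{torsor}, the image of $\ell_1o_n(x)$ in $(R')^1(Z_n)$ is
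$\partial\mu_x$. Part (i) then follows from Proposition \ref{prop:add}\,(ii)
and Lemma \ref{lem:meas}.

If $x$ satisfies $(C_j)$, then $\partial\mu_x=0$ on $Z_{2j+2}$ by Proposition
\ref{prop:add}\,(i). It remains to see that
$R_1^1(Z_{2j+2})\to(R')^1(Z_{2j+2})$ is injective. We may assume that
$R'=L_{K(1)}(K\wedge R)$. The Adams operations give an action of
$\BZ_p^\times$ on $R'$. Modulo each power of $p$, the ring $\pi_*R'$ is the
$\BZ_p^\times$-torsor of trivializations for the formal group of $R_1$, so the
invariants are $\pi_*R_1$. Suppose that $g\in R_1^0(\CP)$ equals $\rho(\eta)$
with $\eta\in P(R')$. As $\rho$ is injective, $\eta$ is invariant, and so
$\eta\in P(R_1)$. We conclude by Proposition \ref{prop:add}\,(iii).
\end{proof}

Together with \eqref{disc} and Lemma \ref{lem:conn}, this gives the following.

\begin{cor}\label{cor:one}
If $R$ is $K(1)$-local, an orientation is $\BE_{2j+1}$ if and only if it is
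$\BE_{2j+2}$, if and only if it satisfies $(C_j)$.
\end{cor}

\begin{rmk}\label{rmk:ando}
To restrict a measure to $p^b\BZ_p$, we average over $L\mapsto\zeta L$ with
$\zeta^{p^b}=1$. For $b=1$, we get
\[
 \mu_x|_{p\BZ_p}=\frac1p\log\frac{\prod_{\zeta^p=1}f(\zeta L)}{\psi f}.
\]
Ando's equation asks that this ratio be constant. Note also that $(C_j)$ holds
if and only if each $\mu_x|_{p^b\BZ_p}$ is constant modulo $p^{jb}$.
\end{rmk}

\begin{ex}\label{ex:chi}
Let $R=R'=K$, and let $y\in\BZ_p$ with $y\not\equiv1\pmod p$. Up to signs and
normalization, Hirzebruch's $\chi_y$-genus is the orientation $x_y$ with
$f=(1-y)/(1-yL)$. Write $M=L^{p^b}$. Up to an additive constant,
\[
 \mu_{x_y}|_{p^b\BZ_p}=p^{-b}\log\frac{1-y^{p^{b-1}}M}{1-y^{p^b}M}.
\]
Let $e_b$ be the valuation of $y^{p^b}-y^{p^{b-1}}$. The logarithm is
divisible by $p^{e_b}$, and its coefficient of $M-1$ has valuation exactly
$e_b$. Thus $(C_j)$ says that $e_b\ge(j+1)b$ for all $b\ge1$. By Corollary
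\ref{cor:one}, there are three cases.
\begin{itemize}
 \item If $y^p=y$, then $x_y$ is $\BE_n$ for every finite $n$.
 \item If $y$ has finite valuation $a\ge1$, then $e_b=ap^{b-1}$. So $x_y$ is
 $\BE_{2a}$ but not $\BE_{2a+1}$.
 \item If $y$ is a unit and $y^{p-1}-1$ has finite valuation $a$, then
 $e_b=a+b-1$. So $x_y$ is $\BE_2$ but not $\BE_3$, although it satisfies
 Ando's equation modulo $p^a$.
\end{itemize}
\end{ex}

\section{Extending quasi-logarithms from the ordinary locus}
\label{sec:descent}

In this section, we show that membership in $\rho P(S)$ can be tested
$K(1)$-locally, at any height. Solving $\rho(\eta)=g$ takes $j$ integrations,
and a priori the constants of integration may have poles along $v_1=0$. The
next lemma will exclude such poles.

Let $S$ be admissible. Choose a $p$-typical coordinate $x$ and write
$u=\sum_{i\ge0}m_ix^{p^i}$, with $m_0=1$. Let $N\subset S_*\otimes\BQ$ be the
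$S_*$-module spanned by the $m_i$, and let $N^2$ be spanned by the products
$m_im_k$.

\begin{lem}\label{lem:N}
For each $a\ge0$, we have $p^{-a}v_2^e\in N^2$ for some $e\ge0$.
\end{lem}

\begin{proof}
We invert $v_2$ and show that $p^{-a}N\subset N^2$. The Hazewinkel generators
satisfy
\[
 p\,m_i=\sum_{k<i}m_kv_{i-k}^{p^k}.
\]
By the relation for $m_{i+1}$ and induction on $i$, each $m_i$ lies in
$pN[v_1^{-1}]$. Hence $N[v_1^{-1}]$ is $p$-divisible, and $p^{-a}v_1^r\in N$
for some $r$.

By the relation for $m_{i+2}$ and induction on $i$, each $m_i$ lies in
$(p,v_1)N$. Hence $N=(p,v_1)^rN=pN+v_1^rN$. Combining these, we get
\[
 p^{-a}N=p^{1-a}N+(p^{-a}v_1^r)N\subset p^{1-a}N+N^2.
\]
As $N\subset N^2$, the claim follows by induction on $a$.
\end{proof}

\begin{prop}\label{prop:descent}
Let $S$ be admissible, and let $S_1=L_{K(1)}S$. If the image of
$g\in S^0(\CP)$ lies in $\rho P(S_1)$, then $g\in\rho P(S)$.
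\end{prop}

\begin{proof}
Write $B=S_*$ and $B_1=\pi_*S_1$. Since $B/p\to B_1/p$ is injective, we have
$B\subset B_1$ and $B_\BQ\cap B_1=B$ inside $(B_1)_\BQ$. The quotient
\[
 (B_1)_\BQ/(B_\BQ+B_1)\cong B/(p^\infty,v_1^\infty)
\]
is filtered by copies of $B/(p,v_1)$, so $v_2$ acts on it injectively.

Let $g=\rho(\eta)$ with $\eta\in P(S_1)$. By Lemma \ref{lem:ql}, we can write
$\eta=\eta_0+Q$, where $\eta_0\in u^2B_\BQ[[u]]$ and $Q\in u^2(B_1)_\BQ[u]$ is
a polynomial. Choose such an expression with $Q$ of least degree. We claim
that $Q=0$.

Otherwise, let $d\ge2$ be its degree and $c$ its leading coefficient. Expand
all series in the coordinate $x$. Since $\delta\eta$ is integral over $B_1$,
the series $\delta Q$ has coefficients in $B_\BQ+B_1$. By \eqref{top}, so does
$c'u_1u_2$, where $c'=d!\,c$. That is,
\[
 c'N^2\subset B_\BQ+B_1.
\]
By Lemma \ref{lem:N} and the injectivity of $v_2$, we get
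$p^{-a}c'\in B_\BQ+B_1$ for all $a$.

Multiply $c'$ by a power of $p$ so that it lies in $B_1$. For each $a$, we
then have $c'\equiv b_a\pmod{p^aB_1}$ with $b_a\in B_\BQ\cap B_1=B$. The
sequence $b_a$ is Cauchy in the $p$-complete ring $B$, and so $c'\in B$. Thus
$c\in B_\BQ$, and we can move $cu^d$ into $\eta_0$. This contradicts the
choice of $Q$.

Now $\eta$ has coefficients in $B_\BQ$, so $\delta\eta$ has coefficients in
$B_\BQ\cap B_1=B$. Therefore $\eta\in P(S)$.
\end{proof}

\section{Orientations at height 2}
\label{sec:two}

Let $R$ have height at most 2. Write $\hR=L_{K(2)}R$ and $A=L_{K(1)}\hR$. Via
$\ell_1$ and $\ell_2$, the fracture square for $\tG$ becomes a pullback
\begin{equation}\label{square}
\vcenter{\xymatrix@R=16pt{
 \tG\ar[r]^{\ell_2}\ar[d]_{\ell_1}&\hR\ar[d]^{\can}\\
 R_1\ar[r]^{\lambda}&A.}}
\end{equation}
Here $\can$ is the localization map and
$\lambda=L_{K(1)}(\ell_2)\circ\ell_1^{-1}$, which is a map of spectra but not
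of rings.

\begin{thm}\label{thm:two}
Let $R$ be a $p$-complete even Landweber exact $\BE_\infty$-ring of height at
most $2$. Let $x$ be a complex orientation of $R$, and let $j\ge0$.
\begin{enumerate}[(i)]
 \item The orientation $x$ is $\BE_{2j+1}$ if and only if it satisfies
 $(C_j)$.
 \item Suppose that $\hR$ is a finite product of Morava $E$-theories over
 algebraically closed fields. Then $x$ is $\BE_{2j+2}$ if and only if it
 satisfies $(C_j)$.
\end{enumerate}
\end{thm}

Part (ii) applies, for instance, to the $p$-completion of $TMF_1(N)$ after
extending scalars to $W(\overline{\mathbb F}_p)$, for $N\ge4$ prime to $p$
(cf.~\cite[Section 2.1]{Zhu}).

We will show that $(C_j)$ leaves a single obstruction, which lies in
$A^0(Z_{2j+2})$ and disappears upon looping once. To remove it altogether, we
need the following lemma. It uses Rezk's expression of $\ell_2$ by Hecke
operators, in the form worked out at height 2 by Zhu \cite[Sections 3.2 and
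4.1]{Zhu}.

\begin{lem}\label{lem:hecke}
Under the hypothesis of Theorem \ref{thm:two}\,(ii), the map
\[
 \lambda+\can\colon\pi_{2w}R_1\oplus\pi_{2w}\hR\to\pi_{2w}A
\]
is onto for every $w\in\BZ$.
\end{lem}

\begin{proof}
By naturality, $\lambda$ is the composite of $R_1\to A$ with the corresponding
map $A\to A$ for the ring $\hR$. We denote the latter by $\lambda$ as well. It
respects the factors of $\hR$. Let $E$ be one of these, with residue field
$k$.

We first compute $\lambda$ in high weight. Let $w\ge2$ and $a\in\pi_{2w}E$.
Applying \cite[Theorems 1.9 and 1.11]{log} to the unit $1+a$ on $S^{2w}$, we
get
\[
 \ell_1(a)=a-\tfrac1p\psi(a),\qquad
 \ell_2(a)=a-Ta+\tfrac1p\phi(a),\qquad
 Ta=\tfrac1p\sum_H\psi_H(a).
\]
Here $H$ runs over the $p+1$ subgroups of order $p$ in the formal group, and
$\phi$ is the power operation for the full $p$-torsion subgroup. Both $\psi$
and $\phi$ act on $\pi_2$ through an isogeny whose derivative is divisible by
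$p$. So $\psi(a)$ and $\phi(a)$ are divisible by $p^w$. In particular, the
Hecke operator $T$ preserves $\pi_{2w}E$, and
\begin{equation}\label{hecke}
 \lambda(a)\equiv a-Ta\pmod p.
\end{equation}
The operator $pT$ is the trace of the total power operation. On $E_0$, this
operation is a local homomorphism that restricts to the Frobenius of $W(k)$
\cite[Section 3.1]{Zhu}. Hence $T$ is Frobenius-semilinear over $W(k)$, and it
is continuous for the topology of the maximal ideal.

Now let $w$ be arbitrary. By completeness, it suffices to prove surjectivity
modulo $p$. Write $\Lambda_w=\pi_{2w}\hR/p$. Being a map of spectra, $\lambda$
commutes modulo $p$ with the Adams self-map $v=v_1^4$. Given
$a\in\pi_{2w}A/p$, choose $r\ge0$ so large that $v^ra\in\Lambda_{w'}$ for some
$w'\ge2$. On each factor $E$, the subspace $v^r\Lambda_w\subset\Lambda_{w'}$
is open and of finite codimension over $k$. Choose a $k$-linear complement
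$F$. By \eqref{hecke}, the composite
\[
 F\xrightarrow{\lambda}\Lambda_{w'}/v^r\Lambda_w\cong F
\]
is the identity minus a Frobenius-semilinear map. This is an \'etale
endomorphism of a vector group, so it is onto, as $k$ is algebraically closed.

We thus find $b\in\Lambda_{w'}$ with
$\lambda(b)\equiv v^ra\pmod{v^r\Lambda_w}$. Since $T$ is continuous and
$\pi_*R$ is dense in $\pi_*\hR$, we can take $b$ in the image of
$\pi_{2w'}R$. Then $v^{-r}b$ comes from $\pi_{2w}R_1/p$, and
$a-\lambda(v^{-r}b)\in\Lambda_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The congruences are necessary by Proposition \ref{prop:one}\,(i). Suppose that
$x$ satisfies $(C_j)$. By \eqref{disc} and Lemma \ref{lem:conn}, we may
replace the obstruction classes by their images in $\tG$-cohomology. Write
$Z=Z_{2j+2}$ and $o=o_{2j+2}(x)$. From \eqref{square}, we have an exact
sequence
\[
 R_1^0(Z)\oplus\hR^0(Z)\to A^0(Z)\to\tG^1(Z)\to
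 R_1^1(Z)\oplus\hR^1(Z)\to A^1(Z).
\]
By Proposition \ref{prop:one}\,(ii), $\ell_1o=0$. Hence $\ell_2o$ maps to zero
in $A^1(Z)$. The map $\hR^1(Z)\to A^1(Z)$ is injective by Propositions
\ref{prop:add}\,(iii) and \ref{prop:descent}, so $\ell_2o=0$. Thus $o$ is the
image of some $a\in A^0(Z)$.

By Proposition \ref{prop:add}\,(iii), $a$ restricts to zero on $Z_{2j+1}$.
Therefore $o_{2j+1}(x)=0$, which proves (i).

By the same proposition, $a$ comes from $A^0(C)$. The spectrum $C$ is bounded
below with free homology, so its Atiyah--Hirzebruch spectral sequences for
$R_1$, $\hR$, and $A$ collapse. Under the hypothesis of (ii), Lemma
\ref{lem:hecke} shows that
\[
 R_1^0(C)\oplus\hR^0(C)\to A^0(C)
\]
is onto on the graded pieces of the skeletal filtrations. These filtrations
are complete, so the map is onto. Hence $a$ lies in the image of
$R_1^0(Z)\oplus\hR^0(Z)$, and $o=0$.
\end{proof}

\section{Orientations at heights up to $p$}
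\label{sec:high}

At higher heights, the fracture square becomes a cube, and gluing involves
higher derived limits. In this section, we control these by the action of the
$(p-1)$'st roots of unity.

\begin{thm}\label{thm:high}
Let $E$ be a Morava $E$-theory of height $h\le p$, and let $j\ge0$. Suppose
that $E$ admits at least one $\BE_{2j+1}$-orientation. Then a complex
orientation of $E$ is $\BE_{2j+1}$ if and only if it satisfies $(C_j)$.
\end{thm}

When the residue field is algebraically closed, $E$ admits an
$\BE_\infty$-orientation \cite[Section 8]{BSY}, so the hypothesis holds for
all $j$.

In view of Theorem \ref{thm:two}, we may assume that $p$ is odd. We take
$R=E$, and we $p$-complete all spaces and spectra. Fix a primitive $(p-1)$'st
root of unity $\zeta\in\BZ_p$. Multiplication by $\zeta$ on $ku$ induces
self-maps of $X_{2j+1}$ and $W_1$, both denoted $m$. They have order dividing
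$p-1$ up to homotopy. We first record a sharper form of Lemma \ref{lem:conn}.

\begin{lem}\label{lem:conn2}
Let $X^\circ$ be the summand of $X_{2j+1}$ on which $m$ acts as $\zeta$. The
map $\CP\to X_{2j+1}$ factors through $X^\circ$, and the cofiber $Z^\circ$ of
$\CP\to X^\circ$ is $(p+2)$-connected.
\end{lem}

\begin{proof}
Write $n=2j+1\ge3$. Our map is the stabilization of a map
$\Sigma^n\CP\to Y_{n+2}$. Stabilization is additive on maps out of a
suspension, so composing with $m$ multiplies the map by $\zeta$. This gives
the factorization.

The Goodwillie tower of $\Sigma^\infty\Omega^\infty$ converges on
$\Sigma^{n+2}ku$, and its layers are the extended powers $D_r$ \cite{AK}. For
$2\le r<p$, the layer $D_r$ is a retract of the $r$-fold smash power, so $m$
acts on it as $\zeta^r\ne\zeta$. For $r\ge p$, the spectrum $\Sigma^{-n}D_r$
has no homotopy below degree $p(n+2)-n>p+2$. Thus
$\pi_iX^\circ\cong\pi_i\Sigma^2ku$ for $i\le p+2$.

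For $i\le2p-2$, we have $\pi_i^s\CP\cong H_i\CP$ at $p$. This group maps
isomorphically to $\pi_i\Sigma^2ku$, since $w!$ is a unit for $w<p$. Finally,
$p+1\le2p-2$ and $\pi_{p+2}\Sigma^2ku=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Necessity is Proposition \ref{prop:one}\,(i). Let $x_0$ be an
$\BE_{2j+1}$-orientation, and suppose that $x=x_0f$ satisfies $(C_j)$. By
\eqref{torsor}, we must extend $f\in G^0(\CP)$ over $X_{2j+1}$. We construct
extensions at each vertex of the fracture cube, glue them, and then lift the
result to $G$.

Given a nonempty subset $I=\{t_1<\cdots<t_r\}$ of $\{1,\ldots,h\}$, let
\[
 G_I=L_{K(t_1)}\cdots L_{K(t_r)}G.
\]
Then $\tG=\lim_IG_I$ \cite{cubes}. The logarithm $\ell_{t_r}$ identifies $G_I$
with the admissible ring $L_{K(t_1)}\cdots L_{K(t_r)}E$. Write $f_I$ for the
image of $f$ in $G_I^0(\CP)$.

Both $x_0$ and $x$ satisfy $(C_j)$. So $f_{\{1\}}\in\rho P(G_{\{1\}})$, by
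Propositions \ref{prop:one}\,(ii) and \ref{prop:add}\,(iii). By naturality,
$f_I\in\rho P(G_I)$ whenever $1\in I$. If $1\notin I$, then
$G_{I\cup\{1\}}=L_{K(1)}G_I$, and the same follows from Proposition
\ref{prop:descent}. By Lemmas \ref{lem:ql} and \ref{lem:deloop}\,(ii), each
$f_I$ extends to a unique primitive class $c_I\in G_I^0(W_1)$. Uniqueness
makes these classes compatible. They define an element $c\in E_2^{0,0}$ in the
spectral sequence
\begin{equation}\label{ss}
 E_2^{s,t}={\lim_I}^s\,G_I^{-t}(W_1)\Longrightarrow\tG^{s-t}(W_1),
 \qquad 0\le s\le h-1.
\end{equation}

We next introduce a second symmetry. The Adams operation $\psi^\zeta$, times a
power of $\zeta$, gives a self-map of $Y_5$ that acts on $\pi_{2d+1}$ as
$\zeta^{d-j}$. It is compatible with the self-map $L\mapsto L^\zeta$ of $\CP$,
as we see on Chern characters. A central element of the Morava stabilizer
group gives an $\BE_\infty$-automorphism of $E$ \cite{GH} that acts on
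$\pi_{2w}E$ as $\zeta^{-w}$. By naturality of the logarithms, it acts likewise
on $\pi_{2w}G_I$. Let $\nu$ be the operator that precomposes with the former
and postcomposes with the latter. It has order dividing $p-1$, it commutes
with $m$, and both act on \eqref{ss}.

We read off the eigenvalues on the graded pieces of the Atiyah--Hirzebruch
filtrations. On $G_I^{-2w}(\CP)$, the operator $\nu$ acts as $\zeta^{-w}$. It
is the identity on $G^0(\CP)$, so it fixes $f$. By uniqueness, $\nu c_I=c_I$.
Also $mc_I=\zeta c_I$, as $c_I$ is primitive.

The rational cohomology of $Y_5$ is exterior on classes $e_d$ of degree
$2d+1$. In $G_I^{-t}(W_1)$, a monomial $e_{d_1}\cdots e_{d_q}$ has its
coefficient in $\pi_{2w}G_I$, where
\[
 2w=2\sum_i(d_i-j)+(2j+1)(q-1)+t.
\]
On such a term, $m$ acts as $\zeta^q$ and $\nu$ acts as
$\zeta^{-((2j+1)(q-1)+t)/2}$. These eigenvalues equal $\zeta$ and $1$ only if
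$p-1$ divides both $q-1$ and $t$. But a differential $d_r(c)$ lies in
$E_r^{r,r-1}$ with $1\le r-1\le h-2\le p-2$. Hence all of them vanish, and $c$
lifts to a class $\tilde c\in\tG^0(W_1)$. By averaging, we may assume that
$\nu\tilde c=\tilde c$.

Consider the restriction of $\tilde c$ to $\CP$ and the image of $f$ in
$\tG^0(\CP)$. Their difference is fixed by $\nu$, and it has positive
filtration in the analog of \eqref{ss} for $\CP$. For $0<s\le h-1$, the group
$G_I^{-s}(\CP)$ vanishes if $s$ is odd, and $\nu$ acts on it as
$\zeta^{-s/2}\ne1$ if $s$ is even. So the difference is zero.

Pulling $\tilde c$ back to $X^\circ$, we see that $\partial f\in G^1(Z^\circ)$
maps to zero in $\tG^1(Z^\circ)$. Since $h\le p$, Lemma \ref{lem:conn2} and
\eqref{disc} give $\partial f=0$. Thus $f$ extends over the summand $X^\circ$,
and hence over $X_{2j+1}$.
\end{proof}

\end{document}
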